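# On the derivation of the kinetic wave equation beyond the Heisenberg time for a nonlinear random matrix model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cubic Schrödinger system whose linear part is an $N\times N$ GUE matrix. We prove that the expected intensity of every eigenmode follows the kinetic wave equation for arbitrarily many kinetic times, and that distinct intensities decorrelate, whenever $N^\delta\le T_{\rm kin}\le N^{2-\delta}$. Dubach, Germain and Harrop-Griffiths reached times of order $T_{\rm kin}^{2/3}$, conjectured the kinetic description for $T_{\rm kin}\ll N$, and expected this restriction to be needed. Our result proves their conjecture and shows that the description survives far past the Heisenberg time $N$, when the nonlinear broadening of a level is much smaller than the level spacing.

## 1. Introduction

### 1.1. Wave turbulence and the Heisenberg time

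Wave turbulence predicts that the statistics of many weakly interacting waves obey a kinetic equation. For the cubic Schrödinger equation on a large torus this is now a theorem. After the equilibrium result of Lukkarinen and Spohn [LS] and results on shorter times such as [BGHS, CG], Deng and Hani reached the kinetic time $T_{\rm kin}$ [DH1, DH2], and then the whole lifespan of the kinetic solution [DH3].

A system with $N$ modes in a bounded frequency range has a second long timescale. This is the *Heisenberg time* $N$, the inverse of the level spacing. After it, the linear flow has resolved the individual eigenvalues and no longer disperses. In the derivations above, $T_{\rm kin}$ is shorter than the Heisenberg time. On a torus this is forced, because exact resonances dominate afterwards [DH2, §1.3].

We show that there is no such barrier in the random matrix model that Dubach, Germain and Harrop-Griffiths [DGH] proposed for waves in a chaotic medium.

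### 1.2. The model

Let $H$ be an $N\times N$ GUE matrix with entries of variance $1/N$, and consider
$$i\dot u-Hu=\mu^2|u|^2u,\qquad u:\mathbb R\to\mathbb C^N,$$
where the nonlinearity acts entrywise. Write $H=\Psi\Lambda\Psi^*$, with $\Psi=(\psi_{jk})$ Haar distributed and independent of the eigenvalues $\lambda_1\le\dots\le\lambda_N$. The amplitudes $a=\sqrt N\Psi^*u$ solve
$$i\dot a-\Lambda a=T^{-1/2}\Psi^*\big(|\Psi a|^2\Psi a\big),\qquad T=T_{\rm kin}:=N^2/\mu^4. \tag{1.1}$$
The $\ell^2$ norm $\|a\|$ is conserved, so solutions are global.

Let $\sigma_{\rm sc}$ be the semicircle law on $[-2,2]$, and define $\nu_k\in[-2,2]$ by $\sigma_{\rm sc}([-2,\nu_k])=k/N$. Fix a Lipschitz function $\rho_0\ge0$ on $[-2,2]$. We take
$$a_k(0)=\alpha_k\xi_k,\qquad \max_k\big||\alpha_k|^2-\rho_0(\nu_k)\big|\le N^{-1/2}. \tag{1.2}$$
The $\alpha_k$ are deterministic. The $\xi_k$ are independent of $H$, and are independent copies of a fixed subgaussian variable with $\mathbb E|\xi|^2=1$. The choice $\xi=1$ includes the data of [DGH]. Gaussian data are also allowed.

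### 1.3. The kinetic limit

The kinetic wave equation is
$$\partial_s\rho=\mathcal C[\rho],\qquad \rho(0)=\rho_0, \tag{1.3}$$
where, with $\rho=\rho(x)$ and $\rho_i=\rho(x_i)$,
$$\mathcal C[\rho](x)=4\pi\int\delta(x-x_1+x_2-x_3)\big(\rho_1\rho_2\rho_3-\rho\rho_2\rho_3+\rho\rho_1\rho_3-\rho\rho_1\rho_2\big)\prod_{i=1}^3d\sigma_{\rm sc}(x_i).$$
This is the equation of [DGH], with the eigenvalue as variable in place of its index.

### 1.4. Timescales and parameter ranges

Let $\mu=N^\beta$, so that $T=N^{2-4\beta}$. For $1/4<\beta<1/2$ and $t\le N^{-\varepsilon}T^{2/3}$, it is proved in [DGH] that $\mathbb E|a_k(t)|^2$ agrees with the first order Taylor expansion of (1.3), on average over $k$. The authors conjecture that (1.3) holds at times of order $T$ in this range of $\beta$. They also argue heuristically that $\beta>1/4$, that is $T\ll N$, is needed for the resonance modulus to equidistribute.

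However, the model has no conservation of momentum. Each mode interacts with $N^3$ triples, and their frequencies equidistribute far below the scale $1/N$. The first new effect comes from the trivial resonances. They shift each frequency by a random amount of order $T^{-1/2}/N$, which produces a phase of order $T^{1/2}/N$ by time $T$. Accordingly, our small parameter is
$$\eta:=T^{-1/2}+T^{1/2}/N.$$
It is small for all $0<\beta<1/2$. Simulations of the GOE version of the model by Frahm and Shepelyansky [FS] place the threshold for thermalization at a value of $\mu$ independent of $N$, that is, at $\beta=0$.

### 1.5. The main result

**Theorem 1.1.** *Let $0<\delta<1$, $L>0$ and $q\ge1$. Let $a$ solve (1.1)–(1.2), and let $\rho$ solve (1.3). There is $c>0$ such that the following holds for all large $N$ and all*
$$N^\delta\le T\le N^{2-\delta},\qquad 0\le t\le LT.$$
*For distinct indices $k_1,\dots,k_q$,*
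$$\Big|\mathbb E\prod_{i=1}^q|a_{k_i}(t)|^2-\prod_{i=1}^q\rho(t/T,\nu_{k_i})\Big|\le N^{-c}. \tag{1.4}$$
*For deterministic numbers $|\varphi_k|\le1$,*
$$\mathbb E\Big|\frac1N\sum_k\varphi_k\big(|a_k(t)|^2-\rho(t/T,\nu_k)\big)\Big|^2\le N^{-c}. \tag{1.5}$$
*Both estimates also hold conditionally on the eigenvalues, outside a set of spectra of probability $O(N^{-A})$ for every $A$.*

The theorem covers $\mu=N^\beta$ for every $0<\beta<1/2$. The range $\beta>1/4$ gives the conjecture of [DGH], for each mode and for any number of kinetic times. The range $\beta<1/4$ lies beyond the Heisenberg time. By (1.5), the kinetic equation describes a typical realization as well as the average. The exponent $c$ that we obtain decreases with $L$, and we make no claim for $\beta\le0$.

The proof uses Feynman diagrams. From Deng and Hani we take the division of time into layers, with the expansion into the past stopped at two-point functions [DH3], and the inversion of the linearized equation through a high power of the linearized operator [DH1]. Wick ordering and the use of Weingarten calculus for this model come from [DGH]. We use the Weingarten expansion of Novak and Matsumoto [No, MN]. The leading diagrams are the melonic ones, as in models with independent random couplings [DELRV, HR].

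Three further points make the long range of times accessible.

- With the right Wick constant, the interaction tensor is exactly traceless. Every cumulant other than the Gaussian pairing then gains a power of $\eta$ per vertex. The proof bounds a network of nonnegative tensors by operator norms, in the spirit of [MS], and uses no dispersion.
- The Gaussian pairings require equidistribution of $\lambda_k\pm\lambda_l$ at scale $1/T$. We prove this for GUE up to $T=N^{2-\delta}$.
- A count of cycles in one bipartite graph controls both the number of diagrams and the amount of the past that has to be expanded.

Section 2 states the main estimates and deduces Theorem 1.1. Section 3 contains the random matrix estimates. Section 4 sets up the diagrams, Section 5 bounds them, and Section 6 evaluates the leading ones.

### 1.6. Properties of the kinetic wave equation

Extend $\rho_0$ to a nonnegative Lipschitz function supported in $[-6,6]$, and solve (1.3) for $x\in\mathbb R$. The values on $[-2,2]$ do not depend on the extension.

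**Lemma 1.2.** *Equation (1.3) has a unique global solution. It is nonnegative, supported in $[-6,6]$, and Lipschitz in $x$ uniformly for $s\in[0,L]$.*

*Proof.* Let $\varsigma$ be the density of $\sigma_{\rm sc}$, and put $F=\varsigma\rho$ and $\check F(x)=F(-x)$. Then $\mathcal C[\rho]=G-\Gamma\rho$, where
$$G=4\pi F*\check F*F,\qquad \Gamma=4\pi\,\varsigma*(2F*\check F-F*F).$$
As $\varsigma\in W^{1,1}$, the operator $\mathcal C$ comes from a bounded trilinear map on $L^\infty$ and on $W^{1,\infty}$. This gives local well-posedness. Iterating with the integrating factor $e^{-\int\Gamma}$ gives nonnegativity and the support property. By symmetry $\|F\|_1$ is conserved, so $|\Gamma|\le C$ and $|G|\le C\|\rho\|_\infty$. Moreover $|\Gamma'|+|G'|\le C\|\rho\|_\infty^2(1+\|\rho\|_{W^{1,\infty}})$. Grönwall's inequality, applied twice, completes the proof. ∎

## 2. Statement of the main estimates and proof of Theorem 1.1

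Unless stated otherwise, $C$ depends only on $\rho_0$, $L$ and the law of $\xi$. We take $N$ large in terms of all fixed parameters.

### 2.1. Wick ordering

Set
$$b_k(t)=\exp\Big(it\lambda_k+\frac{2it\|a(0)\|^2}{T^{1/2}(N+1)}\Big)a_k(t).$$
Then $|b_k|=|a_k|$ and $\dot b=V_t(b,b,b)$, where
$$V_t(b^1,b^2,b^3)_k=-iT^{-1/2}\sum_{k_1,k_2,k_3}\gamma(k,k_1,k_2,k_3)\,e^{it(\lambda_k-\lambda_{k_1}+\lambda_{k_2}-\lambda_{k_3})}\,b^1_{k_1}\overline{b^2_{k_2}}\,b^3_{k_3},$$
$$\gamma(k_0,k_1,k_2,k_3)=\sum_{j_0,\dots,j_3}h_{j_0j_1j_2j_3}\,\overline{\psi_{j_0k_0}}\psi_{j_1k_1}\overline{\psi_{j_2k_2}}\psi_{j_3k_3},$$
$$h_{j_0j_1j_2j_3}=\mathbf 1_{j_0=j_1=j_2=j_3}-\frac{\delta_{j_0j_1}\delta_{j_2j_3}+\delta_{j_0j_3}\delta_{j_1j_2}}{N+1}.$$
The tensor $h$ is traceless: contracting an even slot with an odd slot gives zero. We also have $\|V_t(b^1,b^2,b^3)\|\le3\prod_i\|b^i\|$.

For a diagonal unitary matrix $U$, the substitution $(\Psi,b(0))\mapsto(\Psi U,U^*b(0))$ sends $b(t)$ to $U^*b(t)$. By Haar invariance, we may therefore multiply the $\xi_k$ by independent uniform phases without changing the law of $(|b_k(t)|)_k$. We do so from now on.

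### 2.2. Decomposing the solution

Let $P\ge L$ be a large integer, and put $\theta=L/P$ and $t_p=p\theta T$. We call $I_p=[t_p,t_{p+1}]$ the $p$-th *layer*. Set
$$M=\lceil(\log N)^2\rceil,\qquad D=(\log N)^{2P+3},\qquad \Delta=T^{1/10}.$$
Starting from $\tilde b(0)=b(0)$, define the approximate solution on $I_p$ by $\tilde b=\sum_{m=0}^Mb^{(m)}$, where
$$b^{(0)}=\tilde b(t_p),\qquad b^{(m)}(t)=\sum_{m_1+m_2+m_3=m-1}\int_{t_p}^tV_{t'}\big(b^{(m_1)},b^{(m_2)},b^{(m_3)}\big)\,dt'. \tag{2.1}$$
The linearization about $\tilde b$ is the real linear map
$$\mathcal A(t)w=V_t(w,\tilde b,\tilde b)+V_t(\tilde b,w,\tilde b)+V_t(\tilde b,\tilde b,w).$$
For $t'\le t$ in $I_p$, put $K_0=\mathrm{Id}$ and $K_m(t,t')=\int_{t'}^t\mathcal A(t'')K_{m-1}(t'',t')\,dt''$.

### 2.3. The main estimates

In Section 3.1 we define $\varepsilon$-*regular* spectra, and show that the GUE spectrum is $\varepsilon$-regular with probability $1-O(N^{-A})$ for every $A$. We fix such a spectrum. From now on $\mathbb E$ averages over $\Psi$ and the data, except in the proof of Lemma 3.1.

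In both propositions, $P$ is large depending on the constants $C$, and $\varepsilon$ is small depending on $\delta$ and $P$. The estimates hold for $0\le p<P$ and $t'\le t$ in $I_p$.

**Proposition 2.1** (The Duhamel iterates and the linearized operator). *For $m\le M$ and each fixed $q$,*
$$\mathbb E|b^{(m)}_k(t)|^{2q}\le D^{CPq}\,2^{-2qm},\qquad \mathbb E\|K_m(t,t')\|^2\le N^2\,2^{-2m}.$$

**Proposition 2.2** (The leading order terms). *Let $\kappa_p=3^{-p}\delta/100$. For each fixed $q$ and distinct $k_1,\dots,k_q$,*
$$\Big|\mathbb E\prod_{i=1}^q|\tilde b_{k_i}(t)|^2-\prod_{i=1}^q\rho(t/T,\lambda_{k_i})\Big|\le N^{-\kappa_{p+1}}.$$

We prove the two propositions together by induction on $p$. At step $p$ we write $\kappa=\kappa_p$, and we use only that
$$\rho^j_k:=\mathbb E|\tilde b_k(t_j)|^2\quad\text{satisfies}\quad|\rho_k^j-\rho(j\theta,\lambda_k)|\le N^{-\kappa}\qquad(0\le j\le p). \tag{2.2}$$
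For $p=0$ this follows from (1.2) and property (R1) below.

### 2.4. Proof of Theorem 1.1

Fix a large $A$. In this proof $C$ may depend on $A$. By Proposition 2.1 and Markov's inequality, outside an event of probability $N^{-A}$ we have
$$\|b^{(m)}\|_{L^3(I_p;\ell^2)}+\iint_{t'\le t}\|K_m(t,t')\|\,dt'\,dt\le N^C2^{-m}$$
for all $p<P$ and $m\le M$. Suppose that these bounds hold.

By (2.1), $\sup_{I_p}\|b^{(m)}\|\le N^C2^{-m}$, and hence $\sup_{I_p}\|\mathcal A\|\le N^C$. The error
$$\mathcal E(t)=\tilde b(t_p)+\int_{t_p}^tV_{t'}(\tilde b,\tilde b,\tilde b)\,dt'-\tilde b(t)$$
involves only terms with $m_1+m_2+m_3\ge M$. Thus $\|\mathcal E\|\le N^C2^{-M}$.

Let $\mathcal Lw(t)=\int_{t_p}^t\mathcal A(t')w(t')\,dt'$. Since
$$\mathcal L^{m+1}w(t)=\int_{t_p}^tK_m(t,t')\mathcal A(t')w(t')\,dt',$$
the norm of $\mathcal L^{m+2}$ on $C(I_p;\ell^2)$ is at most $N^C2^{-m}$ for $m\le M$. In particular $\|\mathcal L^{M+2}\|\le1/2$, and so $\|(1-\mathcal L)^{-1}\|\le N^C$. The same bound holds on each initial segment of $I_p$.

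The remainder $w=b-\tilde b$ satisfies
$$(1-\mathcal L)w=w(t_p)+\mathcal E+O\Big(N^C\sup_{[t_p,t]}(\|w\|^2+\|w\|^3)\Big).$$
A continuity argument gives $\sup_{I_p}\|w\|\le N^C(\|w(t_p)\|+2^{-M})$, provided the right side is below a fixed negative power of $N$. Now $2^{-M}$ is smaller than every such power and $P$ is fixed. Induction on $p$ therefore gives $\sup_{[0,LT]}\|b-\tilde b\|\le N^{-A}$.

All moments of $b$ and $\tilde b$ are polynomially bounded, by mass conservation and Proposition 2.1. So the exceptional event is negligible by Cauchy–Schwarz, and the moments of $b$ and $\tilde b$ of any fixed order differ by $O(N^{-1})$ if $A$ is large enough.

Proposition 2.2, Lemma 1.2 and (R1) now give (1.4). To prove (1.5), expand the square. Use (1.4) with $q=1,2$ off the diagonal, and $\mathbb E|b_k|^4\le D^{CP}$ on the diagonal. Finally, irregular spectra contribute a negligible amount, again by mass conservation. ∎

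## 3. Random matrix estimates

We write $X\prec Y$ if $X\le N^{C\varepsilon}Y$ with an absolute constant $C$. Fixed powers of $D$ are $\prec1$.

### 3.1. The eigenvalues

Put $\phi(x)=(1+|x|)^{-1}$ and $S(z)=N^{-1}\sum_ke^{iz\lambda_k}$. The spectrum is $\varepsilon$-*regular* if it has the following four properties.

- **(R1)** $|\lambda_k-\nu_k|\le N^{-2/3+\varepsilon}$ for all $k$, and $|\#\{k:\lambda_k\in J\}-N\sigma_{\rm sc}(J)|\le N^\varepsilon$ for all intervals $J$.
- **(R2)** $|S(z)|\le2\phi(z)+N^{-1/2+\varepsilon}$ for $|z|\le N^3$.
- **(R3)** $\#\{(k,l):|\lambda_k+\lambda_l-E|\le1/T\}\le N^{2+2\varepsilon}/T$ for all $E\in\mathbb R$.
- **(R4)** If $T\ge N$, then for all $E\in\mathbb R$, all $|y|\le N^{1/2}$, and all intervals $J\subset\{N^{5/4}\le|z|\le N^3\}$ of length at most $T$,
$$\Big|\frac1{N^2}\sum_{k\ne l}\int_Je^{iz(\lambda_k+E)}e^{i(\pm z+y)\lambda_l}\,dz\Big|\le N^\varepsilon\frac{T^{1/2}}N.$$

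**Lemma 3.1.** *For every $\varepsilon,A>0$, the GUE spectrum is $\varepsilon$-regular with probability $1-O(N^{-A})$.*

*Proof.* Property (R1) is the rigidity theorem of Erdős, Yau and Yin [EYY].

For the rest we use the determinantal structure of GUE [AGZ, Ch. 3]. Let $\varphi_j$ be the orthonormal Hermite functions for the weight $e^{-Nx^2/2}$. The correlation functions $R_j$ are the determinants of the kernel $\sum_{i<N}\varphi_i(x)\varphi_i(y)$. Hence $R_j\le R_1^{\otimes j}$, by Hadamard's inequality. The identity
$$\varphi_j'=\tfrac12\sqrt N\big(\sqrt j\,\varphi_{j-1}-\sqrt{j+1}\,\varphi_{j+1}\big) \tag{3.1}$$
gives $R_1'=-N\varphi_{N-1}\varphi_N$, so $\|R_1'\|_1\le N$. It follows that $R_1\le N$ and $|\mathbb ES(z)|\le\min(1,1/|z|)$.

It suffices to prove (R2)–(R4) for fixed values of the parameters, with some room. A union bound over a grid of polynomial size then gives uniformity. For $|E|>N$, (R3) and (R4) follow directly from (R1).

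*Proof of (R2).* For bounded real $f$, Andréief's identity and the arithmetic-geometric mean inequality give
$$\mathbb Ee^{\sum f(\lambda_k)}=\det\Big(\int\varphi_i\varphi_je^f\Big)_{i,j<N}\le\Big(\frac1N\int e^fR_1\Big)^N.$$
The right side is the moment generating function for $N$ independent points. So Hoeffding's bound applies to the real and imaginary parts of $S(z)$.

*Proof of (R3).* For $T\le N$, and for the terms $k=l$, use (R1). For $T\ge N$, expand the $m$-th moment of the number of pairs with $k\ne l$. Each term defines a multigraph whose vertices are the distinct indices and whose $m$ edges are the pairs. Integrating along a spanning tree, a component with $j\ge2$ vertices contributes at most $N(CN/T)^{j-1}\le C^jN^2/T$. The moment is therefore at most $C_m(N^2/T)^m$, and Markov's inequality applies.

*Proof of (R4).* Label the eigenvalues in random order. Given the others, any one of them has density $\varphi^2$, where $\varphi$ is a unit vector in the span of $\varphi_0,\dots,\varphi_{N-1}$. By (3.1), $\|(\varphi^2)^{(j)}\|_1\le(4N)^j$ for $j\le N$. Its conditional characteristic function is thus at most $(4N/|z|)^j$, which is smaller than every power of $N$ when $|z|\ge N^{5/4}/2$.

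Expand the $2m$-th moment of the quantity in (R4) into multigraphs as before. A term in which some index occurs only once is negligible, by the previous paragraph. In the other terms, bound each edge by $CN^{-2}T\phi(T(\lambda_k\pm\lambda_l+E))$. A component with $j$ vertices now has $e\ge j\ge2$ edges. Integrating along a spanning tree and using $T\ge N$, we bound it by
$$(C\log N)^eN^{j-2e}T^{e-j+1}\le(C\log N)^e(T/N^2)^{e-1}\le(C\log N)^e(T/N^2)^{e/2}.$$
So the moment is at most $C_m(\log N)^{2m}(T/N^2)^m$. ∎

Dividing the real line into intervals of length $1/T$, we obtain from (R1) and (R3)
$$\Sigma_1:=\sup_E\sum_k\phi(T(\lambda_k-E))\prec1+\frac NT,\qquad \Sigma_2:=\sup_E\sum_{k,l}\phi(T(\lambda_k+\lambda_l-E))\prec\frac{N^2}T. \tag{3.2}$$

Call $f$ *admissible* if $f(x)=\int e^{iyx}\,dm(y)$ for a complex measure $m$ on $[-\Delta/2,\Delta/2]$ of total variation at most $C$. The constant $1$ is admissible. Put
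$$S_f(z)=\frac1N\sum_kf(\lambda_k)e^{iz\lambda_k}=\int S(z+y)\,dm(y).$$

**Lemma 3.2.** *Let $f,f'$ be admissible and $|y|\le2D\Delta$. Then*
$$\int_{|z|\le\Delta}|S_f(z)S_{f'}(\pm z+y)|\,dz\le C. \tag{3.3}$$
*If $J\subset\{\Delta\le|z|\le(L+1)T\}$ is an interval of length at most $T$, then for all $E$ and all choices of signs,*
$$\frac1N\sum_k\Big|\int_JS_f(z)S_{f'}(\pm z+y)e^{iz(E\pm\lambda_k)}\,dz\Big|\prec N^{-\delta/20}. \tag{3.4}$$

*Proof.* The first bound follows from (R2) and Cauchy–Schwarz. For the second we may take $f=f'=1$, provided we allow $\Delta/2\le|z|\le(L+2)T$ and $|y|\le N^{1/2}$. We split $J$ into three parts.

On $|z|\le N^{3/4}$, property (R2) and Cauchy–Schwarz give a bound $\prec\Delta^{-1/2}+N^{-1/8}$.

Let $G(z)$ be the restriction of $S(z)S(\pm z+y)$ to the part of $J$ where $N^{3/4}\le|z|\le N^{5/4}$. By (R2), $\|G\|_2^2\prec N^{-3/4}$. By (R1), the eigenvalues split into $\prec1$ families that are each $N^{-5/4}$-separated. The Plancherel–Pólya inequality gives
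$$\frac1N\sum_k|\widehat G(E\pm\lambda_k)|^2\prec N^{1/4}\|G\|_2^2\prec N^{-1/2},$$
uniformly in $E$. This suffices by Cauchy–Schwarz.

The part $|z|\ge N^{5/4}$ is empty unless $T\ge N$. There, write $S(z)S(\pm z+y)$ as a double sum over eigenvalues. The off-diagonal terms are $\prec T^{1/2}/N$ by (R4). For the diagonal terms, integrate in $z$ and then sum over $k$. They contribute at most $CN^{-2}T\Sigma_1\prec T/N^2$. ∎

### 3.2. Weingarten calculus

We represent each factor $\gamma$ or $\overline\gamma$ by a *vertex* with four *legs*, each carrying an eigenvalue index. Two legs are *plus* (those carrying $\psi$) and two are *minus*. We write $\gamma_v$ for the factor at $v$, and $\Omega_v$ for the sum of the eigenvalues on its minus legs minus the sum on its plus legs.

A *matching* $\sigma$ on a set $B$ of vertices is a bijection from their plus legs to their minus legs. We view it as a directed graph on $B$ and call its edges *strands*. A strand from a vertex to itself is a *tadpole*. Let $\delta_\sigma$ be the indicator that the two ends of each strand carry the same index. We call $(B,\sigma)$ a *simple pair* if $|B|=2$ and $\sigma$ has no tadpole.

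For $|B|\ge2$, let $d(\sigma)$ be the least number of transpositions of plus legs that turn $\sigma$ into a connected matching without tadpoles.

**Lemma 3.3.** *Let $m=|B|\le D/4$. The joint cumulant of $(\gamma_v)_{v\in B}$ has the form $\sum_\sigma c_B(\sigma)\delta_\sigma$. It vanishes if $m=1$. If $m\ge2$, then*
$$|c_B(\sigma)|\le D^{Cm}N^{1-2m-d(\sigma)}. \tag{3.5}$$
*For a simple pair, $c_B(\sigma)=N^{-3}(1+O(N^{-1}))$.*

*Proof.* Order the plus legs. A word $\mathbf w=(x_1y_1)\cdots(x_ly_l)$ in transpositions of plus legs is *monotone* if $x_i<y_i$ and $y_1\le\dots\le y_l$. The Weingarten formula [Co], with the expansion of the Weingarten function in monotone words [No, MN], states that for $N>2m$
$$\mathbb E\prod_{v\in B}\gamma_v=\sum_{\tau}\ \sum_{\mathbf w\text{ monotone}}(-1)^{|\mathbf w|}N^{-2m-|\mathbf w|}Z(\tau)\,\delta_{\tau\mathbf w}.$$
Here $\tau$ runs over matchings, and $Z(\tau)$ is the contraction of $m$ copies of $h$ along $\tau$.

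Join two vertices when a strand of $\tau$ or a letter of $\mathbf w$ does. The quantity $Z$ is multiplicative over the resulting components. A monotone word is the unique monotone shuffle of its restrictions to these components. Hence the cumulant is the sum over connected $(\tau,\mathbf w)$, and $c_B(\sigma)$ collects the connected terms with $\tau\mathbf w=\sigma$.

Since $h$ is traceless, $Z(\tau)=0$ if $\tau$ has a tadpole. This settles $m=1$. In general $|Z(\tau)|\le3^mN^{\#\tau}$, where $\#\tau$ is the number of components of $\tau$. Indeed, choosing one of the two subtracted terms of $h$ at a vertex adds at most one component and costs a factor $1/(N+1)$.

Let $(\tau,\mathbf w)$ be connected, with $\tau$ free of tadpoles. Choose $\#\tau-1$ letters of $\mathbf w$ that connect the components of $\tau$. Move them to the front of the word, conjugating the other letters. A matching has equal in-degree and out-degree at every vertex, so it has no bridge. Each chosen letter therefore merges two components, and creates no tadpole. It follows that
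$$|\mathbf w|\ge\#\tau-1+d(\tau\mathbf w).$$
There are at most $D^{2m}$ matchings and at most $D^{2l}$ words of length $l$. Also $d(\sigma)\le2m$. Summing the geometric series in $|\mathbf w|$ gives (3.5).

For a simple pair, the empty word contributes $N^{-4}Z(\sigma)$, where $Z(\sigma)=N-2N/(N+1)$. The other words contribute $O(N^{-4})$. ∎

### 3.3. Application to sums over resonances

For arbitrary $\omega_v\in\mathbb R$, put
$$g_v=T^{1/2}\phi\big(T(\Omega_v+\omega_v)\big).$$
Up to a constant, $g_v$ bounds $T^{-1/2}\big|\int_Je^{it(\Omega_v+\omega_v)}dt\big|$ for every interval $J$ of length at most $T$.

**Lemma 3.4.** *Suppose that $2\le m=|B|\le D/4$ and that $(B,\sigma)$ is not a simple pair. Fix the index of one strand, and sum over the indices of all the others. Then*
$$|c_B(\sigma)|\sum\prod_{v\in B}g_v\le\big(N^{C\varepsilon}\eta^{1/9}\big)^m.$$

*Proof.* First let $m=2$. If each vertex has one tadpole, then $d(\sigma)\ge1$. At least one of the two strands joining the vertices is summed, so the expression is $\prec N^{-4}T\cdot N^2\Sigma_1\prec\eta^2$. If each vertex has two tadpoles, then $d(\sigma)\ge2$, and the expression is $\prec N^{-5}TN^3\le\eta^2$.

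Now let $m\ge3$, and regard $\tilde g_v=N^{-2}g_v$ as a tensor with four legs. Splitting the legs into two sets turns it into a matrix. Among any three legs, two have the same sign. Hence (3.2) and Schur's test give the following bounds.

1. The Hilbert–Schmidt norm is $\prec1$. It is $\prec N^{-1/2}$ if the index of one leg is fixed.
2. For a $2+2$ splitting, the operator norm is at most $N^{-1}T^{1/2}\Sigma_1\prec\eta$.
3. For a $1+3$ splitting, it is at most $N^{-2}T^{1/2}(N\Sigma_1\Sigma_2)^{1/2}\prec\eta$.

Write $\sigma$ as a connected matching $\tau$ without tadpoles, composed with $d=d(\sigma)$ transpositions. The swap of two tensor factors equals $N\,\mathbb E[U\otimes U^*]$, with $U$ Haar distributed on $\mathrm U(N)$. So the contraction of tensors along $\sigma$ is $N^d$ times an average of contractions along $\tau$, with unitary matrices acting on the legs. These unitaries change none of the three norms.

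Order the vertices and perform the contraction along $\tau$ one vertex at a time. The result is bounded by the product of the operator norms of the vertices, each viewed as a map from the legs leading to earlier vertices to the legs leading to later ones. Call a vertex *mixed* if it has legs of both kinds. Since $\tau$ is connected, has no tadpoles and has $m\ge3$ vertices, each vertex has two distinct neighbours. In a random order it is therefore mixed with probability at least $1/3$.

Suppose that the fixed strand of $\sigma$ joins two different vertices. Impose the fixed index at both ends before removing the transpositions. These two vertices contribute $\prec N^{-1}$ together. In some order, at least $(m-2)/3\ge m/9$ of the other vertices are mixed. Thus
$$\sum\prod_v\tilde g_v\le N^{d-1}\big(N^{C\varepsilon}\eta^{1/9}\big)^m.$$
Suppose instead that the fixed strand is a tadpole. Then the summand does not depend on its index. The sum is $N^{-1}$ times the unrestricted sum, and the same bound follows. We conclude by (3.5). ∎

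## 4. Feynman diagrams

### 4.1. The expansion

Fix $p$ and assume (2.2). The iterate $b^{(m)}$ is a sum over ordered ternary trees with $m$ vertices. Each leaf carries an entry of $\tilde b(t_p)$ or its conjugate. We expand each leaf into trees of layer $p-1$ with at most $M$ vertices (possibly none), and continue down to layer $0$. A leaf of a tree in layer $j$ is a $j$-*leaf*. The $0$-leaves carry the initial data.

We consider products of $q$ such terms and $q$ conjugate terms. The $i$-th term and the $i$-th conjugate term both have root index $k_i$. The result is a forest with $2q$ roots, and with at most $D$ legs and leaves in total. Each edge carries an index. Each vertex $v$ carries a factor $\mp iT^{-1/2}e^{it_v\Omega_v}\gamma_v$. Its time $t_v$ is integrated over a subinterval $J_v$ of its layer, subject to being earlier than the time of its parent.

The operators $K_m$ fit the same description. Write $K_mw=K_m^+w+K_m^-\overline w$. The entry $(K^\pm_m)_{kl}$ is a sum over trees in layer $p$ with at least $m$ vertices. One distinguished leaf carries the index $l$ and is not expanded. The vertices above it have $J_v=[t',t]$. In $\sum_l|(K_m^\pm)_{kl}|^2$, the two distinguished leaves have the same index. We say that they are joined by a *link* of weight $1$.

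Now apply the moment-cumulant formula to the factors $\gamma_v$ and, separately, to the data. The vertices are partitioned into *blocks*, each with a matching $\sigma_B$ and the factor $c_B(\sigma_B)\delta_{\sigma_B}$. The $0$-leaves are partitioned into *groups*. By independence and rotation invariance, the leaves of a group have a common index, and half of them are conjugated. A group of size $2y$ has weight at most $(Cy)^{Cy}$ in absolute value. We call it *large* if $y\ge2$.

Two $j$-leaves form a *closed couple* if the vertices and $0$-leaves that descend from them form a union of blocks and groups. For $j=0$ this means a group of size two. An odd number of $0$-leaves descends from any one leaf, while groups have even size. So any two closed couples are either disjoint or nested.

Sum over all the structures below a maximal closed couple. By the symmetry in Section 2.1, the result is
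$$\mathbb E\big[\tilde b_k(t_j)\overline{\tilde b_l(t_j)}\big]=\delta_{kl}\,\rho^j_k.$$
We replace each maximal closed couple by a link with this weight.

The expectation is now an exact sum over *diagrams*. In a diagram, each leaf is expanded, or belongs to a link, or belongs to a large group. No two expanded leaves form a closed couple, where links now count as groups. We write $n$ for the number of vertices.

By Lemma 1.2, the function $\rho(j\theta,\cdot)$ is bounded in $H^1$, so $\int(1+|y|)^{1/4}|\widehat\rho(j\theta,y)|\,dy\le C$. Truncating its Fourier transform gives an admissible function $f_j$ within $C\Delta^{-1/4}$ of it. By (2.2),
$$\rho^j_k=f_j(\lambda_k)+e^j_k,\qquad|e^j_k|\le2N^{-\kappa}.$$
We split each link accordingly, and call it *smooth* or *rough*. The link of weight $1$ is smooth.

### 4.2. The incidence graph

Declare two edges of the forest equivalent if they meet the two ends of a strand, if they end in the same link or group, or if they are the two root edges with label $i$. The resulting *classes* have constant index. A class that contains a root edge is a *root class*, and the others are *free*. We discard diagrams in which one root class contains two different values of $k_i$.

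Up to sign, the amplitude of a diagram is
$$\mathrm{Amp}=(iT^{-1/2})^n\prod_Bc_B(\sigma_B)\int\sum_{(k_\ell)_{\ell\text{ free}}}\ \prod_\ell W_\ell(k_\ell)\,e^{iz_\ell\lambda_{k_\ell}}\prod_vdt_v. \tag{4.1}$$
Here $W_\ell$ is the product of the weights of the links and groups in the class $\ell$. Each strand in $\ell$ that joins $v$ to $v'$ contributes $\pm(t_v-t_{v'})$ to $z_\ell$, so that $\sum_\ell z_\ell\lambda_{k_\ell}=\sum_vt_v\Omega_v$.

The *incidence graph* has one node for each block, one for each free class, and one *origin* for all the root classes. Each strand is an edge between its block and its class. The graph is connected, because the edges of the forest connect every vertex to a root. Its cyclomatic number is therefore
$$\chi=\#\text{strands}-\#\text{blocks}-\#\text{free classes}\ \ge0.$$
Connectedness does not depend on how the leaves are grouped, or on whether they are grouped at all.

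Put $q^*=0$ if the $k_i$ are distinct, and $q^*=q$ otherwise.

**Lemma 4.1.**

*(a) Let $2y_\ell$ be the number of unexpanded leaves in the class $\ell$. Then*
$$\sum_{\ell\text{ free}}(y_\ell-1)_+\le\chi,\qquad\sum_\ell(y_\ell-1)_+\le\chi+q^*.$$
*In particular, at most $4(\chi+q^*)$ leaves lie in large groups.*

*(b) Let $Y$ be the number of vertices in blocks that meet more than one layer. Then at most $CP(\chi+q^*+Y)$ leaves are expanded.*

*Proof.* (a) Remove all links and groups. A class with $y_\ell\ge1$ breaks into $y_\ell$ paths. This adds $y_\ell-1$ free classes if $\ell$ is free. If $\ell$ is a root class that contains $y'$ of the labels $i$, it adds at least $(y_\ell-y')_+$. The new cyclomatic number is still nonnegative, which gives both inequalities.

(b) Split the large groups into links. This does not increase $\chi$, and it makes every class a cycle. Fix $1\le j\le p$. Call a block *lower* if all its vertices lie in layers below $j$, and *upper* otherwise.

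Cut the cycles at the expanded $j$-leaves and at the strands of upper blocks. Keep only the pieces that lie below the expanded $j$-leaves. These pieces are arcs and uncut cycles. With the lower blocks they form a bipartite graph, whose edges are the strands of the lower blocks.

Let $Q$ be a component of this graph, and let $a_Q$ be its number of arcs. Following the forest upwards shows that $a_Q\ge1$. Since $Q$ is connected,
$$\#\text{strands}(Q)-\#\text{blocks}(Q)-\#\text{uncut cycles}(Q)\ge a_Q-1.$$
Delete the lower blocks and these uncut cycles from the incidence graph. What remains is connected, because each upper block is joined to the origin through vertices in layers $\ge j$. Its cyclomatic number is nonnegative, so
$$\sum_Q(a_Q-1)\le\chi. \tag{4.2}$$

Every expanded $j$-leaf is an end of an arc. By (4.2), the components with $a_Q\ge2$ account for at most $4\chi$ ends. At most $4Y$ components have an arc that ends at a strand of an upper block. At most $4(\chi+q^*)$ contain a leaf from a large group.

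Any other component has a single arc, whose ends are two expanded $j$-leaves. Follow the edges of the forest down from these leaves, or up from any vertex of the component. No other cut is met, so the component consists exactly of their descendants. The two leaves would then form a closed couple, which is excluded. Summing over $j$ completes the proof. ∎

### 4.3. Counting diagrams

**Lemma 4.2.** *Consider the diagrams with $n$ vertices in which each of the following is at most $Z$: the number $\chi$, the number of expanded leaves, the number of leaves in large groups, and the number of vertices outside simple pairs. There are at most $C^nD^{C(Z+q)}$ of them.*

*Proof.* The forest consists of at most $2q+Z$ ternary trees with $n$ vertices in total. Including the choice of the expanded and distinguished leaves, there are at most $C^nD^{C(Z+q)}$ forests. Fix one. There are at most $D^{2Z}$ choices for the large groups. Split them into links by a fixed rule.

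Each class is now an oriented cycle. In the incidence graph, keep the root classes as separate nodes, and add a root node with one edge to the appropriate class for each label $i$. The cycles give a cyclic order of the edges at each class. Choose any cyclic order at the other nodes. We obtain a rooted map with $2n+q$ edges and cyclomatic number at most $Z+q$.

Such a map is a plane tree with at most $Z+q$ extra edges inserted into its corners. So there are at most $C^nD^{C(Z+q)}$ of them.

At each block, record the legs to which its strands are attached. This takes $C$ choices for a simple pair, and $D^{Cm}$ for another block of size $m$. Consecutive strands around a class now determine the edges of the forest and the links. Since the trees are rooted and ordered, these data determine the diagram on the fixed forest. There are at most $n+q$ links, so the choices of smooth and rough links are absorbed in the bound. ∎

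## 5. The approximate solution and the linearized operator

### 5.1. Defects

Order the blocks so that each has a strand in a root class, or in a class met by an earlier block. Choose one such strand and call it the *stem*. A block is a *child* of the class of its stem. A free class is a *child* of the first block that meets it, and we choose one strand joining the two. This defines a spanning tree of the incidence graph. The other $\chi$ strands are *extra*.

A simple pair is *full* if it has three children, that is, if it has no extra strand. A free class is *marked* if it contains an extra strand, a rough link, or more than two unexpanded leaves.

We make the following definitions recursively, starting from the tips of the spanning tree.

- A free class is *clean* if it is unmarked, and each of its children is a near pair with three clean children.
- A full pair with at most one clean child is *branching*.
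- If a full pair has at least two clean children, let $\ell,\ell'$ be the first two in the order of its legs, and call them *used*. We insert $\mathbf 1_{|z_\ell|\le\Delta}+\mathbf 1_{|z_\ell|>\Delta}$ in (4.1). The pair is *near* in the first term and *far* in the second.

From now on these choices are part of the diagram. They multiply the number of diagrams by at most $2^n$.

For a simple pair $B=\{v,v'\}$, put $\zeta_B=t_v-t_{v'}$. If $\ell$ is a clean child of $B$, then $W_\ell$ is an admissible function of the eigenvalue, and
$$z_\ell=\pm\zeta_B+\sum_{B'\text{ child of }\ell}\pm\zeta_{B'}. \tag{5.1}$$
By induction along the tree, $|\zeta_B|$ for a near pair is at most $\Delta$ times the number of pairs in its subtree. So $|\zeta_B|\le D\Delta$ for near pairs, and the sum over $B'$ in (5.1) is at most $D\Delta$ in absolute value.

The number of *defects* $r$ is the total number of:

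1. vertices outside simple pairs;
2. simple pairs that are not full;
3. far pairs;
4. rough links;
5. near pairs that meet two layers.

Call a vertex *bad* if it does not belong to a near pair.

**Lemma 5.1.** *We have $\chi\le3r$. There are at most $Cr$ bad vertices, and at most $CP(r+q^*)$ expanded leaves.*

*Proof.* Extra strands belong only to blocks of the first two kinds in the list, so $\chi\le3r$.

Call a node a *source* if it is a marked class or a block of one of the first three kinds. By Lemma 4.1(a), there are at most $Cr$ sources. By induction along the tree, a free class that is not clean has a source in its subtree. A branching pair therefore has sources below two different children. In a rooted tree, the number of nodes with this property is at most the number of sources. Hence there are at most $Cr$ bad vertices.

It follows that $Y\le Cr$, and Lemma 4.1(b) gives the last claim. ∎

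### 5.2. The bound on amplitudes

**Proposition 5.2.** *A diagram with $n$ vertices and $r$ defects satisfies*
$$|\mathrm{Amp}|\le D^{Cq}(C\theta)^{n/2}N^{-(\kappa-C\varepsilon)r}.$$

*Proof.* *Step 1: Decoupling the bad times.* There are at most $Cr$ constraints $t_v<t_{v'}$ that involve a bad vertex and lie within one layer. Constraints between different layers hold automatically.

Replace each of these constraints by a function of $t_{v'}-t_v$ that rises linearly from $0$ to $1$ on $[0,N^{-D^2}]$, stays equal to $1$ up to $T$, and falls linearly to $0$ on $[T,2T]$. The amplitude changes by at most $N^{CD-D^2}$, which is far below the claimed bound. The Fourier transform of this function has $L^1$ norm at most $D^3$.

At the cost of a factor $D^{Cr}$, we may thus replace these constraints by arbitrary phases $e^{i\omega_vt_v}$. Each bad time then ranges freely over $J_v$.

*Step 2: Summing the used classes and integrating the bad times.* Sum exactly over the index of each used class $\ell$. This gives $NS_{W_\ell}(z_\ell)$. By (5.1), these factors involve only the times of near and far pairs.

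Fix the times of the near pairs and the indices of the unused classes. Integrate over the bad times and take absolute values. A bad vertex outside the far pairs gives at most $Cg_v$. The two times of a far pair are integrated together.

Bound the remaining phases by $1$. Bound the weight of each remaining smooth link by $C$, and of each rough link by $2N^{-\kappa}$. By Lemma 4.1(a), the large groups contribute at most $D^{C(r+q)}$.

*Step 3: Summing the other classes.* Go through the blocks in reverse order. At each block, sum over the indices of its unused children, with all earlier indices fixed. The following bounds are uniform in the earlier indices. They include the coefficient $c_B$ and the powers of $T^{-1/2}$.

- *A block of size $m$ that is not a simple pair.* All terms are nonnegative, so we may enlarge the sum to all strands except the stem. Lemma 3.4 gives $(N^{C\varepsilon}\eta^{1/9})^m$.

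- *A simple pair that is not full.* Use $g_vg_{v'}\le T\phi(T(\Omega_v+\omega_v))$. If the pair has at most one child, the bound is $CN^{-3}TN$. If it has two, then one of them contains exactly one strand of the pair, and the bound is $CN^{-3}TN\Sigma_1$. Both are $\prec T/N^2+1/N$.

- *A branching pair.* Two of the three summed legs at $v$ have the same sign. The bound is $CN^{-3}TN\Sigma_2\prec1$.

- *A far pair.* Fix $t_{v'}$ and take $z=z_\ell$ as the variable in place of $t_v$. It ranges over at most two intervals as in Lemma 3.2. By (5.1), $z_{\ell'}=\pm z+y$ with $|y|\le2D\Delta$. The two unused strands and $\omega_v$ give a phase $e^{iz(E\pm\lambda_k)}$, where $k$ is the index of the third child. By (3.4), the bound is $\prec T^{-1}|J_{v'}|N^{-\delta/20}\le N^{-\delta/20}$.

- *A near pair.* The third child gives a factor $N$. We are left with
$$CT^{-1}\mathbf 1_{|z_\ell|\le\Delta}\,|S_{W_\ell}(z_\ell)S_{W_{\ell'}}(z_{\ell'})|. \tag{5.2}$$

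*Step 4: Integrating the near times.* Drop the remaining order constraints, and use $(t_v,\zeta_B)$ as variables for each near pair. The factor (5.2) depends only on $\zeta_B$ and on the variables $\zeta_{B'}$ of near pairs below $B$. Integrate over the $\zeta_B$ starting with the pairs closest to the origin. By (3.3), each gives $CT^{-1}$.

The integral over $t_v$ then yields $C\theta$ for each near pair. If the pair meets two layers, then $t_v$ is within $D\Delta$ of an endpoint of its layer, and we obtain $CD\Delta/T$ instead.

Every defect has now contributed a factor $\prec N^{-\kappa}$, because $\kappa\le\delta/100$ and $\eta\le2N^{-\delta/2}$. Each bad vertex has cost at most a further $N^{C\varepsilon}$. There are at most $Cr$ bad vertices, so their missing powers of $\theta$ are absorbed in $N^{\varepsilon r}$. ∎

### 5.3. Proof of Proposition 2.1

By Lemmas 4.1, 4.2 and 5.1, there are at most $C^nD^{CP(r+q)}$ diagrams with $n$ vertices and $r$ defects. The constant $C$ here and in Proposition 5.2 does not depend on $P$. We may therefore choose $P$ so large that $C(C\theta)^{1/2}\le1/4$. We then choose $\varepsilon$ with $C\varepsilon\le\kappa_P/4$. Summing over $n$ and $r$ gives
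$$\sum_{n\ge n_0}|\mathrm{Amp}|\le D^{CPq}2^{-n_0},\qquad\sum_{r\ge1}|\mathrm{Amp}|\le N^{-\kappa/2}, \tag{5.3}$$
where the sums run over all diagrams with the indicated property.

For the first estimate of Proposition 2.1, take $n_0=2qm$. For the second, take $q=1$ and $n_0=2m$, and sum over the root index. This bounds the squared Hilbert–Schmidt norms of $K_m^\pm$ in expectation by $ND^{CP}2^{-2m}$. ∎

## 6. The leading order terms

We now prove Proposition 2.2. By (5.3), it suffices to consider diagrams with $r=0$.

The $k_i$ are distinct, so Lemmas 4.1 and 5.1 show that such a diagram has no expanded leaves and no large groups. Its incidence graph is a tree, so no path avoiding the origin joins two root classes. The diagram is therefore a disjoint union of $q$ diagrams with one pair of roots each, and its amplitude is the product of theirs. We may assume that $q=1$.

We are left with the *melonic* diagrams. These lie in layer $p$, have $\chi=0$, and have only simple pairs as blocks. All their links are smooth and all their pairs are near. Each class contains at most one link, by Lemma 4.1(a).

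### 6.1. The limit of one diagram

Consider a melonic diagram with $m$ pairs, and put $s=t/T$. For each pair use the variables $s_B=t_v/T$ and $\zeta_B$. Summing over the free classes gives
$$\mathrm{Amp}=\pm\big(1+O(N^{-1})\big)^m\int W_0(\lambda_k)e^{iz_0\lambda_k}\prod_{\ell\text{ free}}S_{W_\ell}(z_\ell)\prod_B\mathbf 1_{\rm near}\,ds_B\,d\zeta_B,$$
where $0$ denotes the root class. We make three changes to this integral. Each error is estimated as in Step 4 above, with two factors per pair bounded in $L^2$ and the third in $L^\infty$.

1. Replace $S_W(z)$ by $\widehat{W\sigma_{\rm sc}}(z)=\int W(x)e^{izx}d\sigma_{\rm sc}(x)$. By (R1), the difference is at most $CN^{\varepsilon-1}D\Delta$ on the support of the integrand.

2. Consider the set where two of the times $Ts_B$ are within $2D\Delta$ of each other, or one of them is within $2D\Delta$ of $t_p$ or $t$. Its relative measure is $\prec\Delta/T$, measured against $[p\theta,(p+1)\theta]^m$. Outside this set, the domain of integration is given by $p\theta<s_B<s$, by inequalities $s_B<s_{B'}$, and by conditions on the signs of the $\zeta_B$. We impose these conditions everywhere in place of the original ones.

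3. Remove the near cutoffs, and then replace $f_p$ by $\rho(p\theta,\cdot)$. For admissible $W$, the $L^2$ norm of $\widehat{W\sigma_{\rm sc}}$ on $|z|>\Delta$ is at most $C\Delta^{-1/2}$. For any bounded $W$, its $L^2$ and $L^\infty$ norms are at most $C\|W\|_\infty$. So each of these changes costs $C\Delta^{-1/4}$.

We obtain an absolutely convergent integral $\mathrm A(s,\lambda_k)$, where the function $\mathrm A$ does not depend on $N$. It satisfies
$$|\mathrm A|\le(C\theta)^m,\qquad|\mathrm{Amp}-\mathrm A(s,\lambda_k)|\le(C\theta)^mN^{-\delta/50}. \tag{6.1}$$
Let $\rho^{(m)}(s,x)$ be the sum of $\mathrm A(s,x)$ over all melonic diagrams with $m$ pairs, with no restriction on the sizes of the trees. In particular $\rho^{(0)}=\rho(p\theta,\cdot)$.

### 6.2. One pair

For $m=1$, each of the four classes contains exactly one strand. Put $\Omega=x-x_1+x_2-x_3$, and let the links have a real weight $f$.

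Suppose that the two vertices lie in different trees. Their output legs must be matched, and there are two matchings of the inputs. The contribution per unit of $s$ is
$$2\int_{\mathbb R}\int e^{i\zeta\Omega}f_1f_2f_3\prod_id\sigma_{\rm sc}(x_i)\,d\zeta=4\pi\int\delta(\Omega)f_1f_2f_3\prod_id\sigma_{\rm sc}(x_i).$$

Suppose that they lie in the same tree. The edge between them forms a class with one strand and no link. For each of the three positions of the lower vertex there are two matchings, and the middle position has the opposite sign. Adding the conjugate diagrams gives
$$-4\operatorname{Re}\int_0^\infty\!\!\int e^{i\zeta\Omega}f(x)\,(f_2f_3-f_1f_3+f_1f_2)\prod_id\sigma_{\rm sc}(x_i)\,d\zeta.$$
Since $\operatorname{Re}\int_0^\infty e^{i\zeta\Omega}d\zeta=\pi\delta(\Omega)$, the two contributions add up to $\mathcal C[f](x)$.

### 6.3. Proof of Proposition 2.2

In the integral $\mathrm A$, single out the pair $B$ with the largest $s_B$. The parent of each of its vertices is a root or the other vertex of $B$. Cut the diagram at the six edges that leave the roots and $B$ downwards, other than those leading to $B$.

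The proof of (4.2) applies with $B$ as the only upper block. As $\chi=0$, every lower component has exactly one arc, and all the inequalities in that proof are equalities. The diagram is therefore a melonic diagram with one pair, in which each of the three links has been replaced by a melonic diagram. Conversely, every such replacement gives a melonic diagram.

The variables of the three inserted diagrams are constrained only among themselves and by $s_{B'}<s_B$. Integrating them out replaces the weights of the three links by the corresponding functions $\mathrm A(s_B,\cdot)$. By Section 6.2 and induction on $m$, the functions $\rho^{(m)}$ are real and
$$\rho^{(m)}(s)=\sum_{m_1+m_2+m_3=m-1}\int_{p\theta}^s\mathcal C\big[\rho^{(m_1)},\rho^{(m_2)},\rho^{(m_3)}\big](s')\,ds',$$
where $\mathcal C[\cdot,\cdot,\cdot]$ is the symmetric trilinear form associated with $\mathcal C$.

This is the recursion for the Taylor series of (1.3) at time $p\theta$. Since $\theta$ is small, the series converges geometrically in $L^\infty$, and its sum is $\rho(s,\cdot)$.

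All melonic diagrams with $2m\le M$ occur in the expansion of $\mathbb E|\tilde b_k(t)|^2$. The larger ones contribute at most $D^{CP}2^{-M}$ to either sum. Combining (5.3), (6.1) and Lemma 4.2, and restoring general $q$, we obtain
$$\Big|\mathbb E\prod_{i=1}^q|\tilde b_{k_i}(t)|^2-\prod_{i=1}^q\rho(t/T,\lambda_{k_i})\Big|\le N^{-\kappa/2}+D^{CPq}N^{-\delta/50}\le N^{-\kappa/3}.$$
This is Proposition 2.2 in layer $p$. Taking $q=1$ and $t=t_{p+1}$ gives (2.2) for the next layer, which closes the induction. ∎
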